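# The 4-sphere is unrecognizable, and its triangulations lie at busy-beaver distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lishak and Nabutovsky showed that every compact PL 4-manifold has exponentially many triangulations of size at most $N$ whose pairwise bistellar distances exceed any fixed tower of exponentials in $N$. We replace the tower by the busy beaver function of $cN$. We also prove that no algorithm recognizes $S^4$. The main step is the construction of a smooth 2-knot in $S^4$ whose group has unsolvable word problem.

## 1. Results

A *triangulation* of a PL 4-manifold $M$ is a simplicial complex PL homeomorphic to $M$, taken up to isomorphism. Its *size* is its number of 4-simplices. The *distance* between two triangulations is the least number of bistellar moves joining them. Manifolds are connected. We pass freely between the smooth and PL categories, which are equivalent in dimension 4.

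### Previous results

- Lishak and Nabutovsky [LN, Theorem A] found $C>1$ with the following property. For every compact $M^4$, every $m$ and all large $N$, there are $C^N$ triangulations of $M$ of size at most $N$ at pairwise distance at least $\exp_m(N)$. Here $\exp_m$ is the $m$-fold iterated exponential.
- Nabutovsky [N] obtained distances exceeding any given computable function in dimensions at least 5. His result also covers 4-manifolds with sufficiently many $S^2\times S^2$ summands.
- Non-computable distances in $M$ amount to unrecognizability of $M$. Improving on Markov, Shtan'ko, Gordon and Tancer, Kegel, Li and Ren [KLR] proved that $\#_k(S^2\times S^2)$ is PL unrecognizable for $k\ge9$ and topologically unrecognizable for $k\ge7$. They report that Gordon has reached $k=8$ in both categories. Burke [Bu] proved PSPACE-hardness for $k\geq 2$. Both papers record the case of $S^4$ as open; it is Problem 4.53 of the K3 list.

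### New results

Fix a universal machine $\mathcal U$ as in Kolmogorov complexity. Let $\mathrm{BB}(x)$ be the largest integer that $\mathcal U$ outputs on a binary program of length at most $x$. For every computable $f$ and every $c>0$, we have $\mathrm{BB}(cN)>f(N)$ for all large $N$.

**Theorem A.** *There is an absolute constant $c>0$ with the following property. For every compact PL 4-manifold $M$, with or without boundary, and all sufficiently large $N$, there are at least $2^{cN}$ triangulations of $M$ of size at most $N$ whose pairwise distances exceed $\mathrm{BB}(cN)$. Moreover, every sequence of bistellar moves joining two of them passes through a triangulation of size greater than $\mathrm{BB}(cN)$.*

For closed $M$, both the count and the distance are optimal up to replacing $cN$ by $O(N\log N)$. Indeed, a triangulation of size at most $N$ is described by $O(N\log N)$ bits. By Pachner's theorem, breadth-first search computes the distance between two given triangulations of $M$.

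**Theorem B.** *Let $M$ be any compact PL 4-manifold, for example $S^4$. No algorithm decides whether a given triangulated 4-manifold is PL homeomorphic to $M$. The same holds for homeomorphism and for homotopy equivalence.*

**Theorem C.** *Some smooth 2-knot in the standard $S^4$ has a group with unsolvable word problem.*

Theorem C was conjectured by González-Acuña, Gordon and Simon. They showed that it implies that unknottedness of 2-spheres in $S^4$ is undecidable [GGS, §7].

Unlike [LN], we do not use balanced presentations. We make no claim about their triviality problem.

### Method and credit

Section 3 builds a group with unsolvable word problem by repeatedly adjoining an odd-order element that commutes with one involution and one odd-order element. Section 4 derives all these commutation relations from a single relation $[\sigma,u]=1$, and realizes that relation in a 2-knot group. Sections 5 and 6 pass to triangulations.

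Several ideas are borrowed.

- Kanenobu and Miyazaki observed that one relation can do the work of several in sums of twist-spun knots; see [JKRS].
- Lemma 2 is a form of the satellite construction [K].
- Proposition 5 adapts Mihailova's fibre product [M].
- The passage from the word problem to triviality in Section 5 is a standard device; compare [GGS, §4] and [Br].
- The diagonal argument of Section 6 replaces the use of Barzdin's lemma in [N].

## 2. Tools

We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. We say that $h$ *inverts* $g$ if $g^h=g^{-1}$. An element of finite order is the product of its $r$-*parts*, for $r$ prime, and each of these is a power of it.

### 2.1 Amalgams

**Lemma 1.** *Let $G=P*_DB$.*

*(a) If $P'\le P$, $B'\le B$ and $P'\cap D=B'\cap D=D'$, then $\langle P',B'\rangle=P'*_{D'}B'$.*

*(b) Let $H\le P$. Let $H^+$ be generated by $H$ and all $B^\kappa$ with $\kappa\in P$ and $D^\kappa\le H$. Then $H^+\cap P=H$.*

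*(c) Suppose $B=D\times\langle z\rangle$ with $z\neq1$. Then $\langle P,zPz^{-1}\rangle=P*_DzPz^{-1}$. Also $\langle z,z^y\rangle=\langle z\rangle*\langle z^y\rangle$ for every $y\in P\setminus D$.*

*Proof.* Parts (a) and (c) are immediate from the normal form theorem [LS, IV.2].

For (b), note that $H$ permutes the given subgroups $B^\kappa$ by conjugation. So every element of $H^+$ has the form $h\,b_1^{\kappa_1}\cdots b_n^{\kappa_n}$. Take $n$ minimal. Then $b_i\notin D$, since otherwise $b_i^{\kappa_i}\in H$. Also $\kappa_i\kappa_{i+1}^{-1}\notin D$, since otherwise $B^{\kappa_i}=B^{\kappa_{i+1}}$. By the normal form theorem, the element lies in $P$ only if $n=0$. ∎

### 2.2 Surgery

For a smooth 2-knot $\mathcal K\subset S^4$, let $Z(\mathcal K)$ be obtained by replacing its tubular neighbourhood by $D^3\times S^1$. The fundamental group of $Z(\mathcal K)$ is the knot group, and the core circle represents a meridian. Surgery on the core, with one of its two framings, gives back $S^4$. For the unknot, $Z(\mathcal K)=S^1\times S^3$.

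**Lemma 2.** *Let $\mathcal K_1,\dots,\mathcal K_n$ be 2-knots with groups $\Pi_i$ and meridians $\mu_i$. Let $r_1,\dots,r_n\in\Pi_1*\dots*\Pi_n$. Suppose that each $r_i$ becomes $\mu_i^{\pm1}$ when the factors $\Pi_1,\dots,\Pi_{i-1}$ are killed.*

*(a) Surgery on any disjoint circles $O_1,\dots,O_n\subset Z=\#_iZ(\mathcal K_i)$ representing $r_1,\dots,r_n$, with suitable framings, gives the standard $S^4$.*

*(b) The group $(\Pi_1*\dots*\Pi_n)/\langle\!\langle r_2,\dots,r_n\rangle\!\rangle$ is the group of a smooth 2-knot in $S^4$, with meridian $\mu_1$.*

*Proof.* Homotopic circles in a 4-manifold are ambient isotopic. So we may assume that $O_1$ is the core of $Z(\mathcal K_1)$. The appropriate surgery on it gives $\#_{i>1}Z(\mathcal K_i)$. The remaining circles now represent the images of the $r_i$ after $\Pi_1$ is killed. Induction proves (a).

The belt sphere of the surgery on $O_1$ is a 2-knot in the resulting $S^4$. Its exterior is obtained from $Z$ by surgery on $O_2,\dots,O_n$ and deletion of a neighbourhood of $O_1$. Deleting a circle does not change $\pi_1$, which proves (b). ∎

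### 2.3 Twist-spun knots

The $p$-twist spin of a classical knot with meridian $a$ is a smooth 2-knot with meridian $a$. Its group is the classical knot group with $a^p$ made central. The commutator subgroup is the fundamental group of the $p$-fold cyclic branched cover [Z].

For odd $\ell$, the 2-twist spin of the $(2,\ell)$ torus knot has group
$$S(\ell)=\langle z,a\mid z^\ell=1,\ z^a=z^{-1}\rangle .$$
For $p\in\{3,7\}$, the $p$-twist spin of the trefoil has group
$$T_p=\langle a,b\mid aba=bab,\ [a^p,b]=1\rangle=X_p\rtimes\langle a\rangle ,$$
where $X_p$ is the commutator subgroup.

Conjugation by $\Delta=aba$ exchanges $a$ and $b$. Put $x=\Delta a^{-3}$ and $\lambda=\Delta^2a^{-6}$; both lie in $X_p$. Let $\iota$ be the automorphism of order 2 that inverts $a$ and $b$. It inverts $\Delta$, so in $T_p\rtimes\langle\iota\rangle$ we have
$$b^x=a,\qquad \iota^x=\iota\lambda,\qquad [a,\lambda]=1,\qquad\lambda^\iota=\lambda^{-1}.\tag{1}$$
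We write $b_p,x_p,\lambda_p$ when $p$ matters.

*The element $\lambda_3$ has order 2.* Indeed, $X_3$ embeds in $T_3/\langle a^3\rangle\cong SL_2(\mathbb F_3)$, where $\lambda_3$ becomes $-I$.

*The element $\lambda_7$ has infinite order.* Indeed, $X_7$ is the fundamental group of the aspherical manifold $\Sigma(2,3,7)$, so it is torsion-free. Moreover, $\lambda_7$ maps to $a\ne1$ in the $(2,3,7)$ triangle group $T_7/\langle\Delta^2,a^7\rangle$.

Note that $3003=3\cdot7\cdot11\cdot13$, and put
$$\hat T_p=(T_p/\langle a^{3003}\rangle)\rtimes\langle\iota\rangle=X_p\rtimes\langle a,\iota\rangle .$$
Let $\alpha,\beta$ be the $p$-parts of $a,b$ in this group, and put $B_p=\langle\alpha,\beta,\iota\rangle$.

The element $a\alpha^{-1}$ is a power of $a^p$. So it commutes with $a$ and $b$, and equals $b\beta^{-1}$. Hence $\alpha\beta\alpha=\beta\alpha\beta$ and $x=\alpha\beta\alpha^{-2}\in B_p$. Also $\hat T_p=\langle B_p,a\rangle$.

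For $v=\alpha^{(p+1)/2}\beta$ we have $\iota^v=(\iota\alpha)^\beta=\iota\beta\alpha\beta$. This element conjugates $\alpha$ to $\beta^{-1}$. Therefore
$$\langle\iota^v,\alpha\rangle=B_p.\tag{2}$$

## 3. A tower of amalgams

### 3.1 The base

Let
$$W=\langle\sigma,q,\omega\mid\sigma^2=\omega^2=q^5=[\sigma,\omega]=1,\ q^\sigma=q^{-1}\rangle,\qquad\rho=q\sigma .$$
This is an amalgam over $\langle\sigma\rangle$ of a dihedral group of order 10 and a Klein four-group. In particular, $\omega\rho$ has infinite order.

Let $P_0=\langle a\rangle\rtimes W$, where $a$ has order 3003, commutes with $q$, and is inverted by $\sigma$ and $\omega$. The group $\langle a,q\rangle$ is cyclic of order
$$m=15015=3\cdot5\cdot7\cdot11\cdot13 .$$
Let $\tau$ be its generator with $\tau^5=a$ and with 5-part $q$. Write $\tau_r$ for the $r$-part of $\tau$.

By (1) and the orders of $\lambda_3$ and $\lambda_7$, the following maps are embeddings:
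$$J_3=\langle a,\sigma,\omega\rangle\to\hat T_3,\qquad(a,\sigma,\omega)\mapsto(a,\iota,\iota\lambda_3),$$
$$J_7=\langle a,\omega,\rho\rangle\to\hat T_7,\qquad(a,\omega,\rho)\mapsto(a,\iota,\iota\lambda_7).$$
Define
$$Q_0=P_0*_{J_7}\hat T_7,\qquad G_0=Q_0*_{J_3}\hat T_3 .$$

In $G_0$ we have $\sigma^{x_3}=\omega$ and $\omega^{x_7}=\rho$. The group $B_3$ contains $\sigma$ and $\omega$. The group $B_7$ contains $\omega$ and $\rho$, and it normalizes $\langle\tau_3\rangle$.

For $p=3,7$, the element $\omega$ is conjugate to $\iota$ within $B_p$. By (2) we can therefore fix $v_p\in B_p$ with $\langle\omega^{v_p},\tau_p\rangle=B_p$. Consequently, in any group containing $G_0$,
$$\langle\omega^{v_pf},\tau_p\rangle=B_p^f\quad\text{whenever $f$ normalizes }\langle\tau_p\rangle.\tag{3}$$

### 3.2 The tower

We define groups $G_0\le G_1\le\dots\le G_K$, with $K=n+3$, by
$$G_k=G_{k-1}*_{L_k}(L_k\times\langle z_k\rangle),\qquad L_k=\langle\sigma_k,c_k\rangle .$$
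Here $z_k$ has order $\ell_k$, and the data are as follows.

| $k$ | $\sigma_k$ | $c_k$ | $\ell_k$ |
|---|---|---|---|
| $1$ | $\omega^{v_7g}$ | $\tau$ | $11$ |
| $2$ | $\omega$ | $\tau z_1$ | $13$ |
| $3$ | $\omega$ | $\tau^5$ | $3$ |
| $3+j\ \ (1\le j\le n)$ | $\omega^{v_3\kappa_j\zeta_{j-1}v_7}$ | $\tau z_1z_2$ | $3$ |

In the table,
$$g=q^3\omega,\qquad\zeta_0=z_3,\qquad\zeta_j=\zeta_{j-1}z_{3+j}\zeta_{j-1}^{-1}.$$
The parameters $\kappa_1,\dots,\kappa_n$ are arbitrary elements of the subgroup $Y\le G_2$ defined below.

Each $\sigma_k$ is conjugate to $\sigma$ in $G_{k-1}$, and each $c_k$ has odd order. Killing the $z_i$ retracts each $G_k$ onto $G_0$.

Put $y_1=gz_1g^{-1}$ and $y_2=z_2$, and define
$$U_i=\langle\sigma,y_i\rangle,\quad V_i=\langle y_i,y_i^\sigma\rangle,\quad Y=\langle\sigma,y_1,y_2\rangle,\quad Q=\langle Q_0,z_1,z_2\rangle .$$

**Lemma 3.**

*(a) $U_i=\langle\sigma\rangle*\langle y_i\rangle$ for $i=1,2$, and $Y=(V_1\times V_2)\rtimes\langle\sigma\rangle$.*

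*(b) $Y$ centralizes $\omega$, normalizes $\langle a\rangle$, and meets $\langle a,\omega\rangle$ trivially.*

*(c) $G_2=Q*_{J_3}\hat T_3$ and $Q=\langle\omega^{v_7},\tau z_1z_2\rangle$.*

*Proof. The first extension.* By (3), $L_1=\langle B_7^g,\tau\rangle$. Thus $G_1=G_0*_L(L\times\langle y_1\rangle)$, where
$$L=gL_1g^{-1}=\langle\hat T_7,gqg^{-1}\rangle .$$
Lemma 1(b), applied in $Q_0$, gives $L\cap P_0=\langle a,\omega,\rho,gqg^{-1}\rangle$.

Let $P_0$ act on the right on $\mathbb Z/5\cup\{\infty\}$. The element $a$ acts trivially, $q$ acts by $i\mapsto i+1$, $\sigma$ acts by $i\mapsto1-i$, and $\omega$ acts by the transposition $(3\ \infty)$. This respects the relations, because $\sigma$ fixes $3$ and $\infty$.

The element $g$ sends $0$ to $\infty$. So $a$, $\omega$, $\rho$ and $gqg^{-1}$ all fix $0$, while $\sigma$ does not. Hence $\sigma\notin L$, and $U_1=\langle\sigma\rangle*\langle y_1\rangle$ by Lemma 1(a).

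*The second extension.* The primary parts of $\tau z_1$ are $\tau_3$, $q$, $\tau_7$, $\tau_{11}z_1$ and $\tau_{13}$. So $L_2$ contains $g$ and $\omega^g$. The element $\omega^g$ inverts $\tau_{11}$, and it commutes with $z_1$ because it lies in $L_1$. Hence $L_2$ contains $\tau_{11}$ and $z_1$, and
$$L_2=\langle\omega,\tau,y_1\rangle .$$

The element $\rho=\sigma q^{-1}$ inverts $\tau$, commutes with $y_1$, and conjugates $\omega$ to $\omega^{q^{-1}}$. So $\rho$ normalizes $L_2$, and therefore so does $\sigma$.

The retraction to $G_0$ maps $L_2$ onto $\langle\omega,\tau\rangle$. This subgroup does not contain $\sigma$, because there is a homomorphism $P_0\to\mathbb Z/2$ killing $\omega$ and $\tau$ but not $\sigma$. Hence $\sigma\notin L_2$, and $U_2=\langle\sigma\rangle*\langle y_2\rangle$.

*Proof of (a).* Since $V_1\le L_2$, the element $y_2$ centralizes $V_1$. Conjugating by $\sigma$ shows that $y_2^\sigma$ does too. The free product $V_2=\langle y_2\rangle*\langle y_2^\sigma\rangle$ has trivial centre, so $V_1\cap V_2=1$. The retraction to $G_0$ shows that $\sigma\notin V_1V_2$.

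*Proof of (b).* Both $L$ and $L_2$ contain $a$ and $\omega$, which gives the first two claims. The retraction fixes $\langle a,\omega\rangle$ and maps $Y$ onto $\langle\sigma\rangle$, which gives the third.

*Proof of (c).* The splitting holds because $L_1\le Q_0$ and $L_2\le\langle Q_0,z_1\rangle$.

The subgroup $\langle\omega^{v_7},\tau z_1z_2\rangle$ contains $\tau_3$, $q$ and $\tau_7$. It therefore contains $B_7$, and hence $\omega$, $\rho$, $\sigma$ and $g$. It also contains $\tau_{11}z_1$ and $\tau_{13}z_2$. The element $\omega^g$ inverts $\tau_{11}$ and $\tau_{13}$, and commutes with $z_1$ and $z_2$. So the subgroup contains $\tau$, $z_1$ and $z_2$, and equals $Q$. ∎

Each $L_k$ has only two generators. Nevertheless, the remaining steps produce an element whose centralizer in $Y$ has $n$ prescribed generators.

**Lemma 4.** *Let $R=\langle\sigma^{\kappa_1},\dots,\sigma^{\kappa_n}\rangle\le Y$. If $y\in R$, then $\zeta_n^y=\zeta_n$. If $y\in Y\setminus R$, then $\langle\zeta_n,\zeta_n^y\rangle=\langle\zeta_n\rangle*\langle\zeta_n^y\rangle$.*

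*Proof.* Put $H_j=\langle a,\omega,\sigma^{\kappa_1},\dots,\sigma^{\kappa_j}\rangle\le Q$ and $H=H_n$. By Lemma 3(b), we have $H\cap Y=R$ and $J_3^{\kappa_j}\le H$ for every $j$.

Form $H^+$ in $G_2=Q*_{J_3}\hat T_3$ as in Lemma 1(b). Then $B_3^{\kappa_j}\le H^+$ for every $j$, and $H^+\cap Y=R$.

We prove by induction on $j$ that
$$\langle G_2,\zeta_j\rangle=G_2*_{C_j}(C_j\times\langle\zeta_j\rangle)\quad\text{for some $C_j$ with }H_j\le C_j\le H^+.\tag{4}$$
For $j=n$ this gives the lemma, by Lemma 1(c). For $j=0$, take $C_0=L_3=\langle a,\omega\rangle$.

Let $j\ge1$, and write $\zeta=\zeta_{j-1}$, $\kappa=\kappa_j$ and $f=\kappa\zeta v_7$. Each of the three factors of $f$ normalizes $\langle\tau_3\rangle$. Also $\tau_3\in L_{3+j}$, since it is the 3-part of $\tau z_1z_2$. By (3), $L_{3+j}$ contains $B_3^f$.

Both $\kappa$ and $\zeta$ commute with $\omega$, so $B_3^f$ contains $\omega^f=\omega^{v_7}$. By Lemma 3(c), $L_{3+j}$ then contains $Q$, and in particular $v_7$. Thus $L_{3+j}=\langle Q,B_3^{\kappa\zeta}\rangle$. Conjugating by $\zeta^{-1}$ gives
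$$G_{3+j}=G_{2+j}*_{L'}(L'\times\langle\zeta_j\rangle),\qquad L'=\langle\zeta Q\zeta^{-1},B_3^\kappa\rangle .$$
By Lemma 1(a), the splitting in (4) holds with $C_j=L'\cap G_2$.

The element $\zeta$ centralizes $H_{j-1}\le Q$, and $\sigma^\kappa\in B_3^\kappa$. So $H_j\le C_j$.

For the other inclusion, note that $L'\le\langle H^+,\zeta G_2\zeta^{-1}\rangle$. By induction and Lemma 1(c), this is a subgroup of $G_2*_{C_{j-1}}\zeta G_2\zeta^{-1}$. Since $C_{j-1}\le H^+$, Lemma 1(b) shows that it meets $G_2$ exactly in $H^+$. So $C_j\le H^+$. ∎

### 3.3 Encoding a word problem

**Proposition 5.** *Let $\Gamma=\langle\gamma_1,\dots,\gamma_d\mid\mathcal R\rangle$ be a finite presentation. One can choose $\kappa_1,\dots,\kappa_n$, and a computable map $w\mapsto y(w)$ from words in the $\gamma_i$ to words in $\sigma,y_2$ of length $O(|w|+1)$, so that*
$$y(w)\in R\iff w=1\text{ in }\Gamma .$$

*Proof.* Let $\Phi$ be the free product of groups of order 2 generated by $\xi_0,\dots,\xi_{2d}$. Let $w^*\in\Phi$ be obtained from $w$ by substituting $\xi_{2i-1}\xi_{2i}$ for $\gamma_i$. Let $\Phi_0$ be the normal closure of all $[\xi_i,r^*]$ with $0\le i\le2d$ and $r\in\mathcal R$.

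We claim that $[\xi_0,w^*]\in\Phi_0$ if and only if $w=1$ in $\Gamma$. If $w=1$, then $w^*$ is central modulo $\Phi_0$, which gives one direction.

For the other, embed $\Gamma$ in $\operatorname{Sym}(\Gamma)$. Every permutation is a product of two permutations of order at most 2: use two reflections on each cycle. So there is a homomorphism $\Phi\to\langle\xi_0\rangle*\operatorname{Sym}(\Gamma)$ that fixes $\xi_0$ and sends each $w^*$ to $w$. It kills $\Phi_0$, and it does not kill $[\xi_0,w^*]$ when $w\ne1$. This proves the claim.

The finitely many pairs $(\xi_i,\xi_i)$ and $(\xi_i,\xi_i^{r^*})$ generate the fibre product
$$\{(\phi,\phi')\in\Phi\times\Phi:\phi^{-1}\phi'\in\Phi_0\}.$$

For $k=1,2$, put $h=\sigma^{y_k}\sigma^{y_k^2}$. Then $\langle\sigma,h\rangle\cong\mathbb Z/2*\mathbb Z$, so $\xi_i\mapsto\sigma^{h^i}$ embeds $\Phi$ in $U_k$.

By Lemma 3(a), $Y$ is identified with the subgroup of $U_1\times U_2$ generated by $V_1\times V_2$ and $(\sigma,\sigma)$. Under this identification, every pair of conjugates of $\sigma$ equals $\sigma^\kappa$ for some $\kappa\in V_1\times V_2$. Choose the $\kappa_j$ so that the $\sigma^{\kappa_j}$ are the generating pairs above. Then $R$ is the fibre product, and we take $y(w)=(1,[\xi_0,w^*])\in V_2$. ∎

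## 4. Realizing the tower in a 2-knot group

Fix the tower given by Proposition 5.

### 4.1 One relation suffices

Let $A_0$ be the free product of $\langle\sigma,t\mid\sigma^2=1,\ t^\sigma=t^{-1}\rangle$, $T_3$ and $T_7$, modulo the relations that identify both meridians with $t^5$. For $1\le k\le K$, put
$$A_k=\langle A_{k-1},z_k\mid z_k^{\ell_k}=1,\ z_k^{d_k}=z_k^{-1}\rangle,$$
where
$$d_1=t,\qquad d_2=t^2z_1^2,\qquad d_3=t^{20},\qquad d_k=(d_2^2z_2^4)^{2^{k-3}}\quad(k\ge4).$$

Put $e_k=t^{2^{k-1}m}$. The element $z_1$ commutes with $t^2$, the element $z_2$ commutes with $d_2^2$, and $z_1^m=z_2^m=1$. It follows that $e_k=d_k^m$ for $k\ne3$, and that $e_3=d_3^{m/5}$. Thus $e_k$ is always an odd power of $d_k$. Since $e_{k+1}=e_k^2$ and $e_1=(t^5)^{3003}$, we obtain:

> **(5)** The element $e_k$ inverts $z_k$. It commutes with $t,T_3,T_7,z_1,\dots,z_{k-1}$, and it is inverted by $\sigma$.

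In particular, $\langle e_k\rangle$ is normal in $A_{k-1}$, and so is its centralizer. Likewise $E=\langle e_{K+1}\rangle$ is normal in every $A_k$, and is centralized by every conjugate of every $z_i$.

Choose multiples $\theta$ and $i_0$ of $2^K$ such that $\theta\equiv1\pmod m$ and $\tau^{2i_0}=q$. The group $G_k$ is generated by $\sigma,\tau,X_3,X_7,z_1,\dots,z_k$. *We read words in these generators as elements of $A_k$ by putting $\tau=t^\theta$.*

Write $\sigma_k=f_k\sigma f_k^{-1}$, where $f_k$ is such a word for an element of $G_{k-1}$. Define
$$u_0=x_3x_7t^{i_0},\qquad u_k=z_k^{f_k}u_{k-1},\qquad\Lambda_k=A_k/\langle\!\langle[\sigma,u_k]\rangle\!\rangle .$$

**Lemma 6.**

*(a) For $k\ge1$, in any quotient of $A_k$, the relation $[\sigma,u_k]=1$ is equivalent to the two relations $[\sigma,u_{k-1}]=1$ and $[\sigma_k,z_k]=1$.*

*(b) Put $\omega=\sigma\lambda_3$ and $\rho=t^{2i_0}\sigma$. In any quotient of $A_0$, the relation $[\sigma,u_0]=1$ is equivalent to the three relations*
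$$b_3^\sigma=b_3^{-1},\qquad b_7^\omega=b_7^{-1},\qquad\omega\lambda_7=\rho .$$

*Proof.* (a) Put $z=z_k^{f_k}$, $\bar z=z^\sigma$ and $e=e_k$. By (5), $e$ inverts both $z$ and $\bar z$, and commutes with $u_{k-1}$.

Suppose $[\sigma,zu_{k-1}]=1$. Then $\sigma^z=u_{k-1}\sigma u_{k-1}^{-1}$ inverts $e$. So $\sigma\sigma^z=\bar z^{-1}z$ commutes with $e$, which gives
$$\bar z^{-1}z=(\bar z^{-1}z)^e=\bar zz^{-1}.$$
Thus $z^2=\bar z^2$. Both elements have odd order, so $z=\bar z$. This says $[\sigma_k,z_k]=1$, and $[\sigma,u_{k-1}]=1$ follows. The converse is clear.

(b) Write $a=t^5$. The relation $[\sigma,u_0]=1$ says $\sigma^{x_3x_7}=\rho$. Suppose it holds.

Both $\sigma$ and $\rho$ invert $a$, and $x_p$ commutes with $a^p$. So $\sigma^{x_3}=x_7\rho x_7^{-1}$ inverts both $a^3$ and $a^7$, and therefore inverts $a$. Since $a=b_3^{x_3}$, it follows that $\sigma$ inverts $b_3$. By (1), $\sigma^{x_3}=\omega$.

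Next, $\rho=\omega^{x_7}$ inverts $a=b_7^{x_7}$, so $\omega$ inverts $b_7$. By (1) again, $\rho=\omega\lambda_7$.

Conversely, the three relations and (1) give $\sigma^{x_3}=\omega$ and $\omega^{x_7}=\rho$. ∎

Put $\bar\Lambda_k=\Lambda_k/E$.

**Lemma 7.** *Reading words as above defines an embedding $G_k\to\bar\Lambda_k$ for $0\le k\le K$.*

*Proof.* In $\bar\Lambda_k$ we have $\tau^m=1$ and $t^{2i_0}=\tau^{2i_0}$. We also have $t=\tau e_1^j$, where $j=(1-\theta)/m$ is odd.

*The case $k=0$.* Since $e_1$ centralizes $X_3$ and $X_7$, the element $\tau^5$ acts on them as the meridian does. By Lemma 6(b), $\sigma$ acts on $X_3$ as $\iota$, and $\omega$ acts on $X_7$ as $\iota$. Moreover, $\omega$ inverts $\tau^5$, and $\omega^2=(\sigma\omega)^2=1$ and $\omega\lambda_7=q\sigma$.

So the defining relations of $G_0$ hold, and we get a homomorphism $G_0\to\bar\Lambda_0$. By Lemma 6(b), sending $t\mapsto\tau$ defines a left inverse.

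*The inductive step.* Suppose $G_{k-1}\le\bar\Lambda_{k-1}$. Substitute $t=\tau e_1^j$ in the definition of $d_k$ and use (5). This gives
$$d_k=c_k^{2^{k-1}}e_k^{j'},$$
where $j'=5j$ if $k=3$ and $j'=j$ otherwise. Here $c_k$ has odd order and commutes with $e_k$, whose order is a power of 2. Hence $\langle d_k\rangle=\langle c_k\rangle\times\langle e_k\rangle$.

Killing $X_3$, $X_7$, the $z_i$ and $t^{2^K}$ maps $\bar\Lambda_{k-1}$ onto the dihedral group of order $2^{K+1}$. This uses $2^K\mid i_0$. The map sends $G_{k-1}$ into $\langle\sigma\rangle$. It sends $\langle e_k\rangle$ injectively onto a nontrivial group of rotations. Therefore
$$\tilde L:=\langle\sigma_k,d_k\rangle=\langle e_k\rangle\rtimes L_k,\qquad\tilde L\cap G_{k-1}=L_k .$$

Let $\tilde L$ act on $\langle z_k\rangle\cong\mathbb Z/\ell_k$, with $e_k$ acting by inversion and $L_k$ acting trivially. Then $d_k$ acts by inversion and $\sigma_k$ acts trivially. So Lemma 6(a) says exactly that
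$$\bar\Lambda_k=\bar\Lambda_{k-1}*_{\tilde L}(\langle z_k\rangle\rtimes\tilde L).$$
By Lemma 1(a), the subgroups $G_{k-1}$ and $L_k\times\langle z_k\rangle$ generate a copy of $G_k$. ∎

Write $\Lambda=\Lambda_K$ and $u=u_K$. Sending $t\mapsto\tau$ and $z_i\mapsto1$ defines a homomorphism $\psi:\Lambda\to G_0$.

*The element $u$ has infinite order in $\Lambda$.* To see this, note that $J_p$ normalizes $\langle a\rangle$, while $x_p$ does not, by (1). So $x_p\notin J_p$. Hence $\psi(u)=x_3\cdot(x_7\tau^{i_0})$ is cyclically reduced of length two in $\hat T_3*_{J_3}Q_0$.

### 4.2 The knot

**Proposition 8.** *For every finitely presented group $\Gamma$ there exist:*

- *a smooth 2-knot $\mathcal K\subset S^4$, with group $\Pi$ and meridian $\mu$;*
- *an element $\lambda\in[\Pi,\Pi]$ of infinite order;*
- *a computable map $w\mapsto\hat w$ from words in the generators of $\Gamma$ to words of length $O(|w|+1)$ that represent elements of $[\Pi,\Pi]$.*

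*If $w=1$ in $\Gamma$, then $\hat w=1$ in $\Pi$. Otherwise $\hat w$ has infinite order and $\langle\hat w\rangle\cap\langle\lambda\rangle=1$.*

*Proof.* Take two further copies $T'$ and $T''$ of $T_3$. Call their meridians $\mu$ and $s$, and their copies of the involution $\lambda_3$ $\sigma'$ and $\sigma$, respectively. Consider the following free product of 2-knot groups, in this order:
$$T'*T_3*T_7*S(\ell_1)*\dots*S(\ell_K)*T'' .$$
Let $z_k$ be the torsion generator of $S(\ell_k)$, and put $t=(\sigma\sigma')^2$. Then $\sigma$ inverts $t$. Let $\Pi$ be the quotient by the following relations:

- the meridians of $T_3$ and $T_7$ both equal $t^5$;
- the meridian of $S(\ell_k)$ equals $d_k$, for each $k$;
- $s=u$.

Killing $T'$ kills $t$, because $\sigma^2=1$. The word $d_k$ involves only $t$ and the $z_i$ with $i<k$. The word $u$ is a product of conjugates of the $z_i$ with $x_3x_7t^{i_0}$. So in each relation, the right side dies when the preceding free factors are killed. By Lemma 2(b), with $r_1=\mu$, the group $\Pi$ is a 2-knot group with meridian $\mu$.

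We now show that $\Lambda$ embeds in $\Pi$. The subgroup $\langle\sigma,t\rangle\le\Lambda$ is dihedral. Let $\langle\sigma,\sigma'\rangle$ be the dihedral group in which $\sigma\sigma'$ has twice the order of $t\in\Lambda$, possibly infinite. Put
$$\Lambda'=\Lambda*_{\langle\sigma,t\rangle}\langle\sigma,\sigma'\rangle,\qquad t=(\sigma\sigma')^2 .$$
Both $\langle\sigma,u\rangle\le\Lambda$ and $\langle\sigma,s\rangle\le T''$ are isomorphic to $\mathbb Z/2\times\mathbb Z$. So we can form the amalgam
$$T'*_{\langle\sigma'\rangle}\Lambda'*_{\langle\sigma,\,u=s\rangle}T''.$$

Its relations are those of $\Pi$, together with $[\sigma,u]=1$ and consequences of these. But $[\sigma,u]=1$ already holds in $\Pi$, because $u=s$ and $[\sigma,s]=1$ in $T''$. So the amalgam is $\Pi$, and $\Lambda\le\Pi$.

Write $\zeta_n$ as a conjugate of $z_K$, and let $\zeta\in\Lambda$ be the element this word represents. Put
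$$\hat w=[\zeta,\zeta^{y(w)}],\qquad\lambda=\lambda_7 .$$
We apply Lemma 4, Proposition 5 and Lemma 7.

- If $w=1$, then $\zeta^{y(w)}\in\zeta E$. Since $\zeta$ centralizes $E$, we get $\hat w=1$.
- If $w\ne1$, then $\hat w$ has infinite order already in $\Lambda/E$.

Finally, $\psi(\hat w)=1$, while $\psi(\lambda)$ has infinite order. So $\langle\hat w\rangle\cap\langle\lambda\rangle=1$. ∎

Taking $\Gamma$ with unsolvable word problem proves **Theorem C**.

## 5. Triangulations of linear size

**Proposition 9.** *For every finitely presented group $\Gamma$ there is an algorithm that assigns to each word $w$ eight closed triangulated PL 4-manifolds $\Sigma_\epsilon(w)$ of size $O(|w|+1)$, with the following properties.*

- *If $w=1$ in $\Gamma$, then all eight are simply connected, and at least one is the standard PL $S^4$.*
- *If $w\ne1$, then none is simply connected.*

*Proof. The manifolds.* Take the data of Proposition 8. Let $Z=Z(\mathcal K)\#(S^1\times S^3)\#(S^1\times S^3)$, so that $\pi_1Z=\Pi*\langle h_1\rangle*\langle h_2\rangle$. Put
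$$r_1=\mu^{-1}\hat w^{-1}\hat w^{h_2},\qquad r_2=h_1^\lambda h_1^{-2},\qquad r_3=h_2^{h_1}h_2^{-2}.$$
The manifolds $\Sigma_\epsilon(w)$ are obtained by surgery on three disjoint circles representing these elements. The index $\epsilon$ runs over the eight choices of framing. All eight manifolds have the same fundamental group.

If $w=1$, then $r_1=\mu^{-1}$. Lemma 2(a) shows that one of the eight is $S^4$.

Suppose $w\ne1$. Then $\hat w$ and $\hat w\mu$ have infinite order, so $\Pi'=\langle\Pi,h_2\mid\hat w^{h_2}=\hat w\mu\rangle$ is an HNN extension. The group $\langle\lambda\rangle$ meets both associated subgroups trivially; for $\langle\hat w\mu\rangle$, this follows by abelianizing. By Britton's lemma, $\lambda$ and $h_2$ freely generate a free subgroup of $\Pi'$.

They also do so in
$$\Pi''=\langle\lambda,h_1,h_2\mid h_2^{h_1}=h_2^2,\ h_1^\lambda=h_1^2\rangle .$$
Indeed, $\Pi''$ is an HNN extension with stable letter $\lambda$, and $\langle h_2\rangle\cap\langle h_1\rangle=1$. Therefore $\pi_1\Sigma_\epsilon(w)=\Pi'*_{\langle\lambda,h_2\rangle}\Pi''$, which is nontrivial.

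*The triangulations.* Fix circles $O_2,O_3$ representing $r_2,r_3$. Away from them, fix a regular neighbourhood $\mathcal V\subset Z$ of a bouquet of circles $o_0,o_1,\dots,o_l$. Choose it so that $o_0$ is null-homotopic in $Z$, and $o_1,\dots,o_l$ represent the generators of $\pi_1Z$. Fix a circle $O\subset\operatorname{int}\mathcal V$ representing $o_0$.

Sliding 1-handles gives PL homeomorphisms $\phi_i^\pm$ of $\mathcal V$, for $1\le i\le l$. On $\pi_1\mathcal V$, the map $\phi_i^\pm$ sends $o_0$ to $o_0o_i^{\pm1}$ and fixes the other generators. Spelling out $r_1$ gives a composite $\phi$ of $|r_1|$ of these maps such that $\phi(O)$ represents $r_1$ in $Z$.

Let $Z_\epsilon$ be $Z\setminus\operatorname{int}\mathcal V$ surgered on $O_2$ and $O_3$. Let $\mathcal V_\epsilon$ be $\mathcal V$ surgered on $O$. We may then take
$$\Sigma_\epsilon(w)=Z_\epsilon\cup_{\phi|\partial\mathcal V}\mathcal V_\epsilon .$$

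Fix a triangulation $\mathcal S$ of $\partial\mathcal V$. A triangulation of the boundary of a compact PL manifold extends over the manifold [A]. So we can fix, once and for all:

- triangulations of each $Z_\epsilon$ and each $\mathcal V_\epsilon$ that extend $\mathcal S$;
- for each $\phi_i^\pm$, a triangulation of $\partial\mathcal V\times[0,1]$ with ends $\mathcal S$ and $\phi_i^\pm(\mathcal S)$.

After adding collars, we may assume that all boundaries are full subcomplexes. Gluing these pieces then yields simplicial complexes. Stack the $|r_1|$ cylinders corresponding to the letters of $r_1$ between $Z_\epsilon$ and $\mathcal V_\epsilon$. This computably triangulates $\Sigma_\epsilon(w)$ with $O(|w|+1)$ simplices. ∎

## 6. Proofs of Theorems A and B

Let $\varphi_0,\varphi_1,\dots$ be a standard enumeration of the partial computable functions on binary strings. Put
$$\mathcal H=\{1^i0\eta:\varphi_i(\eta)\text{ halts}\}.$$
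For a binary string $\eta$, let $\gamma_\eta$ be the corresponding positive word in letters $\gamma_0,\gamma_1$. Consider the recursively presented group
$$\langle\gamma_0,\gamma_1,\delta,\delta'\mid[\delta',\delta^{\gamma_\eta}]=1\ \ (\eta\in\mathcal H)\rangle .$$

It is an HNN extension of a free group, with stable letter $\delta'$. The elements $\delta^{\gamma_\eta}$, over all binary strings $\eta$, form a basis of the subgroup they generate. So by Britton's lemma, $w_\eta=[\delta',\delta^{\gamma_\eta}]$ is trivial exactly when $\eta\in\mathcal H$.

By Higman's embedding theorem [LS, IV.7], this group embeds in a finitely presented group $\Gamma$. We apply Proposition 9 to this one group.

Fix a triangulation $\mathcal M$ of $M$ that has a 4-simplex disjoint from the boundary. Using that simplex, form the simplicial connected sums
$$\mathcal T_\epsilon(\eta)=\mathcal M\,\#\,\Sigma_\epsilon(w_\eta).$$
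They are computable from $\eta$. Their size is at most $C_1|\eta|+C_2$, where $C_1$ is absolute and $C_2$ depends on $\mathcal M$. They satisfy:

**(i)** If $\eta\in\mathcal H$, then all eight have fundamental group $\pi_1M$, and at least one is a triangulation of $M$.

**(ii)** If $\eta\notin\mathcal H$, then none has fundamental group isomorphic to $\pi_1M$. Indeed, by Grushko's theorem, their fundamental groups have larger rank.

**Proof of Theorem B.** Take any of the three notions of equivalence. By (i) and (ii), $\eta\in\mathcal H$ if and only if some $\mathcal T_\epsilon(\eta)$ is equivalent to $M$. A recognition algorithm would therefore decide the halting problem. ∎

**Proof of Theorem A.** Call two triangulated 4-manifolds *$D$-close* if, up to isomorphism, they are joined by a sequence of bistellar moves that either has length at most $D$ or uses only complexes of size at most $D$. This relation is decidable by a finite search. Complexes that are $D$-close have isomorphic fundamental groups.

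By Kleene's recursion theorem, there is an index $i$ such that $\varphi_i$ carries out the following procedure, which refers to $i$ itself. The input has the form $1^{|p|}0\,p\,j$, where $p$ and $j$ are binary strings. Put $n=|j|$.

1. Run $\mathcal U$ on $p$. If it halts, let $D$ be its output.
2. For every $j'\in\{0,1\}^n$ and every $\epsilon$, compute $\mathcal T_{j',\epsilon}=\mathcal T_\epsilon(1^i0\,1^{|p|}0\,p\,j')$.
3. Look for the lexicographically first pair $(j',j'')$ with $j'\ne j''$ such that some $\mathcal T_{j',\epsilon'}$ is $D$-close to some $\mathcal T_{j'',\epsilon''}$.
4. If there is no such pair, halt. If there is one, halt if and only if $j=j'$.

Fix $n$, and choose $p$ with $|p|\le n$ and $\mathcal U(p)=D=\mathrm{BB}(n)$. Steps 1–3 terminate, and their outcome is the same for all $j\in\{0,1\}^n$.

Suppose step 3 finds a pair $(j',j'')$. Then the procedure halts for $j'$ and not for $j''$. By (i) and (ii), two $D$-close complexes have non-isomorphic fundamental groups, which is impossible.

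So no pair is found, and the procedure halts for every $j$. By (i), for each $j$ we can choose $\epsilon(j)$ so that $\mathcal T_{j,\epsilon(j)}$ triangulates $M$. This gives $2^n$ triangulations of $M$, no two of which are $\mathrm{BB}(n)$-close.

Their size is at most $C_1(3n+i+2)+C_2$, and $i$ does not depend on $n$. Put $c=1/(4C_1)$ and $n=\lceil cN\rceil$. For large $N$ the size is at most $N$, which proves the theorem. ∎
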